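\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\ord}{\mathcal O}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Phase slips beyond the Eckhaus boundary\\ -- The failure of saturation --}
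\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fate of sideband-unstable wave trains of the complex Ginzburg-Landau equation
\[
\partial_t\Psi=(1+i\alpha)\partial_x^2\Psi+\Psi-(1+i\beta)\Psi|\Psi|^2,\qquad \alpha\ne\beta,
\]
on the real line. In part of the parameter plane, weakly nonlinear theory predicts that the instability saturates at small amplitude. We prove that on the line it never does. Generic localized perturbations, however small, grow to a size which remains of order one as the wave number approaches the sideband threshold. In an explicit parameter region, which meets the supercritical one, they create infinitely many phase slips, for every unstable wave train of nonzero wave number. The local wave number is carried across the unstable band by a weak, slowly accelerating source. We construct this source up to exponentially small errors in spaces of holomorphic functions, and we suppress the competing instabilities with a Carleman estimate.

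\textbf{Keywords.} Eckhaus instability, wave trains, phase slips, modulation equation, Carleman estimate
\end{abstract}

\section{Introduction}

Near the onset of an oscillatory instability, spatially extended systems are described by the complex Ginzburg-Landau equation
\begin{equation}\label{GL}
\partial_t\Psi=(1+i\alpha)\partial_x^2\Psi+\Psi-(1+i\beta)\Psi|\Psi|^2,\qquad x\in\R,\quad \Psi(x,t)\in\C,
\end{equation}
with $\alpha,\beta\in\R$. Its basic patterns are the wave trains
\[
\Psi_q(x,t)=\sqrt{1-q^2}\,e^{i(qx+\Omega(q)t)},\qquad \Omega(q)=-\beta-Bq^2,\qquad B:=\alpha-\beta .
\]
Throughout, $B\neq0$. We consider nonzero wave numbers, and by reflection we may take $q\in(0,1)$.

The wave train $\Psi_q$ is \emph{sideband unstable} if the phase diffusivity
\[
D(q)=1+\alpha\beta-\frac{2q^2(1+\beta^2)}{1-q^2}
\]
is negative. If $1+\alpha\beta>0$, then $D$ changes sign at a wave number $\zeta_s\in(0,1)$. In the parameter region $\mathcal A_s$ of \cite{vH,HRS} this is the first instability, so that $\zeta_s$ is the Eckhaus boundary \cite{Eck}. Below the Eckhaus boundary small localized perturbations decay \cite{BK,CEE,Kap}. Stability at the boundary was proved in \cite{GSWZ} for $\alpha=\beta=0$, and in \cite{Buk} for short-wave destabilization in two space dimensions. At a distance $\varepsilon^2$ beyond it, modulations of size $\varepsilon^2$ formally obey a KdV equation \cite{vH}. Haas, de Rijk and Schneider \cite{HRS} justified this for analytic data and times of order $\varepsilon^{-3}$. The growth rates are of order $\varepsilon^4$, so the outcome of the instability is not seen on that time scale.

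For wave number selection it is the outcome that matters. A pattern can only shed wavelengths through \emph{phase slips}, that is, through zeros of $\Psi$. The closest rigorous result is due to Eckmann, Gallay and Wayne \cite{EGW}. They proved that phase slips occur for $\alpha=\beta=0$, periodic perturbations, and wave numbers above $1/\sqrt2$; the Eckhaus boundary is then $1/\sqrt3$. Their proof uses the Lyapunov functional of the real equation. A recent asymptotic and numerical study for weakly complex coefficients is \cite{LKK}.

For $\alpha\ne\beta$ a different picture has emerged. Janiaud et al.\ \cite{Jan} found that the instability is supercritical if
\begin{equation}\label{super}
\alpha^2(1-6\beta^2)-\alpha(2\beta^3+16\beta)-8-\beta^2>0 .
\end{equation}
On a ring it then saturates in a small modulation without phase slips. Saturated states have been seen in experiments \cite{MCD}, and simulations on large rings show regular or chaotic modulations which keep their winding number \cite{MHS,Tor,BTB}. One may therefore expect small perturbations to remain small on the line as well, as they do beyond a supercritical Turing instability \cite{MS}.

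The purpose of this paper is to show that this is false. We prove the following for a generic perturbation in $H^m(\R)$, and hence for arbitrarily small ones.
\begin{itemize}
\item If $1+\alpha\beta>0$, the amplitude reached by the perturbation does not tend to zero as the wave number decreases to $\zeta_s$. This covers all $(\alpha,\beta)$ considered in \cite{HRS}.
\item If
\begin{equation}\label{region}
\alpha\beta\le\beta^2,\qquad 1+\alpha^2\le10(1+\beta^2),
\end{equation}
then every spectrally unstable wave train develops infinitely many phase slips, however close it is to the Eckhaus boundary.
\end{itemize}
The region \eqref{region} contains all $|\alpha|\le|\beta|$. It also contains supercritical parameters such as $(\alpha,\beta)=(2,-2/5)$.

Beyond $\zeta_s$ the local wave number formally obeys a Burgers equation with negative viscosity. This ill-posed equation has solutions which emerge from a constant and change by an amount of order one, while their gradients stay small. We show that solutions of \eqref{GL} follow them. Several ingredients have well-known origins. Weak defects and their description by Burgers fronts are studied in \cite{DSSS}. The logarithmic acceleration law is modelled on the construction of Khanin, Khmelev and Sobolevskii \cite{KKS} for forced Hamilton-Jacobi equations. The iteration on shrinking complex domains follows Neishtadt \cite{Nei}. Solvability by convex weights and duality goes back to Tr\`eves and H\"ormander, see \cite{Hor}. The last step is an instability argument of the type of \cite{GS}.

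The paper is organized as follows. In \S\ref{s:mod} we separate the phase from the slaved variables, and in \S\ref{s:par} we examine the spectrum. The results are stated in \S\ref{s:main}. The complex domains and weights are introduced in \S\ref{s:setup}, and the construction is carried out in \S\ref{s:proof}. In \S\ref{s:disc} we discuss rings, random data, and the cases which remain open. The appendix contains the estimates for the Burgers equation.

\medskip
\textbf{Notation.} We write $f\lesssim g$ or $f=\ord(g)$ for $|f|\le Cg$, and $f\asymp g$ for two-sided bounds. The letter $c$ denotes small positive constants. The dependence of constants on parameters is specified in \S\ref{s:setup}.

\section{The equations for the modulation}\label{s:mod}

Write $\Psi=e^{r+i\varphi}$ and put
\[
q=\varphi_x,\quad R=1-q^2,\quad n=e^{2r}-R,\quad \kappa=r_x,\quad E=\varphi_t-\Omega(q),\quad \cT=\partial_t+2Bq\partial_x .
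\]
Then $\cT q=E_x$, and \eqref{GL} is equivalent to
\begin{equation}\label{polar}
\begin{split}
E&=q_x+\alpha\kappa_x-\beta n+2q\kappa+\alpha\kappa^2,\\
n_x&=2qq_x+2(R+n)\kappa,\\
\kappa_x&=\alpha q_x+n+2\beta q\kappa-\kappa^2+\frac{\cT n-2qE_x}{2(R+n)} .
\end{split}
\end{equation}
Let $U=(n,\kappa)$, and ignore for a moment the terms $\kappa^2$, $n\kappa$ and the last fraction. The last two equations read
\[
U_x=A_1U+b_1q_x,\qquad A_1=\begin{pmatrix}0&2R\\1&2\beta q\end{pmatrix},\qquad b_1=\begin{pmatrix}2q\\ \alpha\end{pmatrix}.
\]
Solving for $U$ and inserting the result into the first equation gives $E=D(q)q_x+l(q)U_x$ with a row vector $l(q)$. On the other hand, $(1+\alpha^2)q_x=E-Bn-2q(1+\alpha\beta)\kappa$. Eliminating $q_x$ gives $U_x=A(q)U+b(q)E$, where
\begin{equation}\label{trdet}
\operatorname{tr}A=-\frac{4qB}{1+\alpha^2},\qquad \det A=-\frac{2RD}{1+\alpha^2}.
\end{equation}
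For $D\neq0$ these three new equations are independent linear combinations of the old ones. We restore the ignored terms and set $U=-A^{-1}bE+V$. Then \eqref{polar} is equivalent to the system
\begin{equation}\label{mod}
E-D(q)q_x-l(q)V_x=\mathcal N_1,\qquad V_x-A(q)V=\mathcal N_2
\end{equation}
for $(\varphi,V)$. The $\mathcal N_i$ are holomorphic functions of $q$ and of the six quantities on the right of
\begin{equation}\label{Nbound}
|\mathcal N_i|\lesssim |q_x|^2+|E|^2+|V|^2+|E_x|+|\cT E|+|\cT V|,
\end{equation}
as long as these are small. By \eqref{trdet}, if $D<0$ then both eigenvalues of $A$ have real parts of the sign of $-B$. This is where $q\ne0$ is needed.

\section{The parameter regime}\label{s:par}

Linearizing \eqref{GL} with $\Psi=\Psi_q(1+v)$ gives
\[
v_t=\cL_qv:=(1+i\alpha)(v_{xx}+2iqv_x)-(1+i\beta)R(v+\bar v).
\]
The symbol of this system for $(v,\bar v)$ has the eigenvalues
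\[
\lambda_\pm(k)=-k^2-R-2i\alpha qk\pm\sqrt{(1+\beta^2)R^2+\big(2qk+i(\alpha k^2+\beta R)\big)^2},
\]
cf.\ \cite{vH,HRS}. We have $\Re\lambda_-\le-R$ and $\Re\lambda_+=-Dk^2+\ord(k^4)$. Define
\[
\nu_1=\frac{1+\alpha\beta}{1+\alpha^2},\qquad \nu_2=\frac{1+\beta^2}{1+\alpha^2},\qquad
N(p)=\frac{(p+2\nu_1)(p+1)^2}{p^2+2\nu_1p+\nu_2}\quad(p\ge0).
\]
The denominator is positive. With $y=p+2\nu_1$, the derivative $N'(p)$ is a positive multiple of the cubic
\[
P(p)=\nu_2(p+1+2y)-y^2(1-p).
\]
We call $q\in(0,1)$ \emph{regular} if $D(q)<0$ and $4q^2/(1-q^2)$ is not a critical value of $N$ on $(0,\infty)$. Thus all sideband-unstable wave numbers are regular, with at most three exceptions.

\begin{lemma}\label{l:spec}
\textup{(i)} Let $I_0$ be a compact interval of regular wave numbers. For all sufficiently small $s>0$ and all $q\in I_0$, the equation $\Re\lambda_+(k)=s$ has finitely many real solutions. At each of them $\lambda_+$ is a simple eigenvalue and $\Re\lambda_+'\ne0$.

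\textup{(ii)} If \eqref{region} holds and $\Psi_\zeta$ is spectrally unstable, then all $q\in[\zeta,1)$ are regular.
\end{lemma}

\begin{proof}
Write the principal square root as $\varrho_1+i\varrho_2$ and let $p=k^2/R$. Squaring and comparing real and imaginary parts gives
\[
\big(\varrho_1^2-(k^2+R)^2\big)\Big(1+\frac{\varrho_2^2}{(k^2+R)^2}\Big)
=(1+\alpha^2)Rk^2\,\frac{p^2+2\nu_1p+\nu_2}{(p+1)^2}\Big(\frac{4q^2}{R}-N(p)\Big).
\]
So $\Re\lambda_+$ is a positive multiple of $k^2(4q^2/R-N(p))$. Where $\Re\lambda_+>-R$, we have $\varrho_1>0$, so $\lambda_+$ is simple and smooth. For regular $q$ all zeros $k\neq0$ of $\Re\lambda_+$ are therefore simple. Moreover, $\Re\lambda_+'\ne0$ for small $k\ne0$, and $\Re\lambda_+\to-\infty$ as $|k|\to\infty$, both uniformly on $I_0$. Compactness gives (i).

For (ii) it suffices to show that $P>0$ whenever $y>0$, because $D<0$ is equivalent to $4q^2/R>N(0)$. This is clear for $p\ge1$. For $p<1$, $P$ is concave in $y$ and positive at $y=0$. By \eqref{region} we have $y\le p+2\nu_2$ and $\nu_2\ge1/10$. At $y=p+2\nu_2$,
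\[
P=\nu_2(1-p+4p^2)+4\nu_2^2p-p^2(1-p)\ge\tfrac1{20}\big((2p-1)^2(5p+2)+p\big)>0 .\qedhere
\]
\end{proof}

\section{Main results}\label{s:main}

We say that $\Psi$ has a \emph{phase slip after time $t_0$} if there is a closed disc in $\R\times(t_0,\infty)$ on whose boundary $\Psi$ does not vanish and has nonzero winding number. In particular, $\Psi$ has a zero in the disc.

\begin{theorem}\label{t:main}
Let $\alpha\ne\beta$ and $m\ge1$. Let $\zeta$ be regular, and let $I$ be the maximal interval of regular wave numbers containing $\zeta$. There is a dense $G_\delta$-set of $v_0\in H^m(\R,\C)$ for which the solution of \eqref{GL} with $\Psi(\cdot,0)=\Psi_\zeta(\cdot,0)+v_0$ has the following properties.
\begin{enumerate}
\item[\textup{(i)}] For every $q\in I$ there are $x_j\in\R$ and $t_j\to\infty$ such that $\Psi(x_j+\cdot,t_j)\to\Psi_q(\cdot,0)$ locally uniformly.
\item[\textup{(ii)}] If $\sup I=1$, then $\Psi$ has a phase slip after every time $t_0$.
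\end{enumerate}
\end{theorem}

We call such $v_0$ \emph{generic}. Since there are only finitely many exceptional wave numbers, we obtain the first claim of the introduction.

\begin{corollary}
Let $\alpha\ne\beta$ and $1+\alpha\beta>0$. There is $\zeta_*\in(\zeta_s,1]$ such that for all $\zeta\in(\zeta_s,\zeta_*)$ and generic $v_0$,
\[
\limsup_{t\to\infty}\ \sup_{x\in\R}\big||\Psi(x,t)|^2-(1-\zeta^2)\big|\ge\zeta_*^2-\zeta^2 .
\]
\end{corollary}

The second claim follows from Lemma \ref{l:spec}(ii).

\begin{corollary}
Let $\alpha\ne\beta$ satisfy \eqref{region}, and let $\Psi_\zeta$, $\zeta\ne0$, be spectrally unstable. Then generic perturbations of $\Psi_\zeta$ in $H^m$ produce phase slips at arbitrarily late times.
\end{corollary}

Theorem \ref{t:main} is deduced from the following statement.

\begin{theorem}\label{t:key}
Let $\zeta\ne\zeta_1$ be the endpoints of a compact interval $I_0$ of regular wave numbers, and let $m\geq 1$, $\varepsilon>0$.
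\begin{enumerate}
\item[\textup{(i)}] There are $v_0\in C_c^\infty(\R,\C)$ with $\|v_0\|_{H^m}<\varepsilon$, $x_*\in\R$ and $t_*>1/\varepsilon$ such that
$|\Psi(x_*+x,t_*)-\Psi_{\zeta_1}(x,0)|<\varepsilon$ for $|x|\le1/\varepsilon$.
\item[\textup{(ii)}] If $1-\zeta_1$ is smaller than a positive constant depending only on $\alpha,\beta$, there is $v_0\in C_c^\infty(\R,\C)$ with $\|v_0\|_{H^m}<\varepsilon$ for which $\Psi$ has a phase slip after time $1/\varepsilon$.
\end{enumerate}
\end{theorem}

We use one known fact about \eqref{GL}, see \cite{Mie}. In one space dimension, every bounded continuous initial condition gives a unique global solution, which is bounded in terms of $\alpha$, $\beta$ and the supremum of the data. The difference of two solutions thus solves a complex heat equation with a bounded potential. Hence
\begin{equation}\label{lip}
\|e^{-|x|}(\Psi-\tilde\Psi)(t)\|_{L^\infty}\le Ce^{\Lambda t}\|e^{-|x|}(\Psi-\tilde\Psi)(0)\|_{L^\infty},
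\end{equation}
where $C,\Lambda>0$ depend only on $\alpha,\beta$ and a bound for the data.

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\zeta_1$ and $\varepsilon$, and consider one of the conclusions of Theorem \ref{t:key} about $\Psi$. By \eqref{lip}, the set of all perturbations in $H^m$ for which it holds is open. It is also dense. Indeed, let $v_1\in H^m$ be arbitrary, and take $v_0$ from Theorem \ref{t:key}, with norm as small as we like. Use the perturbation $v_1+e^{i\zeta y}v_0(\cdot-y)$. After a translation by $y$ and multiplication by $e^{-i\zeta y}$, the initial condition converges boundedly and locally uniformly to $\Psi_\zeta(\cdot,0)+v_0$ as $y\to\infty$. By \eqref{lip}, the conclusion holds for large $y$. Now intersect over rational $\zeta_1\in I\setminus\{\zeta\}$ and over $1/\varepsilon\in\N$, and apply Baire's theorem.
\end{proof}

\section{The functional analytic set-up}\label{s:setup}

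Fix $\zeta,\zeta_1$ as in Theorem \ref{t:key}. We choose parameters in the following order: first $\theta,c_1>0$ small, then $a>0$ small, then $\delta\in(0,a^3)$ small, and finally $T$ large. Put
\[
L=\delta T,\qquad M=a^{-3},\qquad \tau_0=T\exp\Big(-\frac{|2B(\zeta_1-\zeta)|}{a\delta}\Big),\qquad \sigma_j=T+\tau_0+jM\quad(j\ge0).
\]
Constants do not depend on $a,\delta,T,j$. From Lemma \ref{l:app} to the end of \S\ref{s:proof} they may depend on $a$. Constants $C_\delta$ may depend on $a$ and $\delta$, but not on $T$. Note that $\tau_0/T$ is independent of $T$.

\subsection{Domains and weights}

Let $S=\{\sigma\in\C:|\arg\sigma|\le\theta\}\cup\{0\}$. For $\sigma\in\sigma_0+S$, let $\Sigma(\sigma)$ be the union of the \emph{lens}
\[
\Big\{z\in\C:\Big|\arg\frac{\sigma z}{L-z}\Big|\le2\theta\Big\}\cup\{0,L\},
\]
the sector $L+S$, and their images under $z\mapsto-z$. Thus
\[
\Sigma(\sigma)=\{x+iy:-y_-(x)\le y\le y_+(x)\},
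\]
where the $y_\pm$ have Lipschitz constants at most $\tan3\theta$ and $y_\pm(x)\asymp\dist(x,\{0,\pm L\})$. Put
\[
O(\sigma)=\{z:\dist(z,\Sigma(\sigma))<1\},\qquad
\cG_j=\{(z,\sigma):\sigma\in\sigma_j+\operatorname{int}S,\ z\in O(\sigma)\}.
\]
On $\cG_0$ we use the weights $d=1+\dist(z,\partial O(\sigma))$ and
\begin{gather*}
\rho=\frac1{|\sigma|}+\frac1{|\sigma-T|+|z|/\delta}+\frac1{(|z|+|\sigma|/L)^2},\qquad
\vartheta=\Big(\frac T{|\sigma|}\Big)^{1/3},\\
\omega=\Big(1+\frac{|z|}{L+|\sigma|^{1/2}}\Big)^{-1},\qquad
W=\vartheta\omega\big(\rho+(\rho/d)^{2/3}\big),\qquad W'=W+\rho\omega .
\end{gather*}
The local length scale $\rho^{-1/2}$ is uniformly Lipschitz, and for large $T$
\begin{equation}\label{weights}
\rho^{1/2}\lesssim\frac{L+|\sigma|^{1/2}}{|\sigma|}\lesssim\delta\vartheta^{3/2},\qquad
\vartheta W'\lesssim W,\qquad \frac{\rho\omega}{d}\lesssim\delta^{2/3}W .
\end{equation}
We also need the larger set $\cG^+\supset\cG_0$. It is the union of the polydiscs of radius $c_1\rho^{-1/2}$ centered at the points $(z_0,\sigma)$ with $\sigma\in\sigma_0+S$, $z_0\in\Sigma(\sigma)$. On $\cG^+$ each derivative of a holomorphic function costs a factor $\rho^{1/2}$. We decrease $c_1$ finitely many times for such Cauchy estimates without further comment.

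\subsection{The Burgers model}

Define
\[
H_\pm=\tfrac12\erfc\Big(\frac{L\mp z}{2\sqrt\sigma}\Big),\qquad H=H_++H_-,\qquad h_*=2\log H,
\]
and
\[
u=\partial_zh_*,\qquad \ell=\frac{2\partial_z(H_+-H_-)}H,\qquad \cD=\partial_\sigma-u\partial_z .
\]
Since $H_\pm$ solve the heat equation, we have
\begin{equation}\label{CH}
\partial_\sigma h_*=\tfrac12u^2+u_z,\qquad \cD w-w_{zz}=H^{-1}(\partial_\sigma-\partial_z^2)(Hw),\qquad \cD\ell=\ell_{zz}.
\end{equation}
The odd function $u$ is a Burgers shock at $z=0$ between two rarefaction waves centered at $\pm L$. The even function $\ell$ is a holomorphic substitute for $|u|$, and it labels the characteristics. The next two lemmas are proved in the appendix.

\begin{lemma}\label{l:H}
Consider a polydisc of $\cG^+$ whose center satisfies $\Re z_0\ge0$. Put $\ell_0=(L-z)/\sigma$ if $z_0$ is in the lens, and $\ell_0=0$ otherwise. On this polydisc, $|H|\asymp|H_+|>0$ and
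\begin{gather*}
|u-\ell_0|\lesssim\rho^{1/2}\omega^4,\qquad
|\ell-\ell_0|\lesssim\frac{\omega^4}{|\sigma|^{1/2}+|L-z|},\qquad
|\ell_z|\lesssim\frac{\omega^4}{|\sigma|},\\
|2h_*-uz+\ell L|\lesssim\log T,\qquad |\ell(z+u\sigma)-uL|\lesssim1 .
\end{gather*}
\end{lemma}

By symmetry and Cauchy's estimate it follows that, on $\cG^+$,
\[
|u|+|\ell|\lesssim\delta\vartheta,\qquad |u_z|\lesssim\rho\omega^4,\qquad |\ell_{zz}|\lesssim\rho^{1/2}\omega^4/|\sigma| .
\]

\begin{lemma}\label{l:lin}
Let $f$ be holomorphic on $\cG_j$ with $|f|\le W$. The solution of $\cD w-w_{zz}=f$, $w|_{\sigma=\sigma_j}=0$, given by \eqref{CH} and Duhamel's formula is holomorphic on $\cG_j$. On $\cG_{j+1}$ it satisfies
\begin{equation}\label{wnorm}
|w|\lesssim\omega,\quad |w_z|\lesssim\rho^{1/2}\omega,\quad |w_{zz}|+|\cD w|\lesssim W',\quad |\partial_z\cD w|+|\cD^2w|\lesssim aW .
\end{equation}
\end{lemma}

All holomorphic functions on $\cG_j$ and $\cG^+$ constructed below are real for real arguments.

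\section{Proof of Theorem \ref{t:key}}\label{s:proof}

\subsection{Outline}

We reverse time and pass to a co-moving frame:
\[
\sigma=-t,\qquad X=x-2B\zeta t,\qquad \varphi=\zeta x+\Omega(\zeta)t+\frac h{2B},\qquad \mu=-D>0 .
\]
With $\partial_\sigma$ taken at fixed $X$, we have $q=\zeta+h_X/(2B)$, $\cT=-\partial_\sigma+h_X\partial_X$, and
\begin{equation}\label{burgers}
-2BE=h_\sigma-\tfrac12h_X^2,\qquad -2B(E-Dq_x)=h_\sigma-\tfrac12h_X^2-\mu(q)h_{XX}.
\end{equation}
So the leading part of \eqref{mod} is well posed in $\sigma$, and its shocks are sources in the original time.

Let $\tau=\sigma-T$. In \S\ref{s:first} we deform the Burgers model so that its shock, of strength $\ord(\delta)$, changes its speed by an amount of order $a\delta$ whenever $\tau\le T$ is halved. At $\tau\asymp\tau_0$ the wave number next to the shock has reached $\zeta_1$.

All wave trains met on the way are unstable, so an algebraically small residual is of no use. In \S\ref{s:improved} we reduce the residual to $\ord(e^{-c_0\tau})$, with $c_0$ independent of $\delta$. This rate may still be much smaller than the growth rates. We therefore do not solve an initial value problem for the error. Instead, \S\ref{s:carl} provides a right inverse of the linearization on functions which decay like $e^{-s\tau}$, with $s<c_0$. It yields an exact solution in \S\ref{s:error}, and the phase slip in \S\ref{s:slip}.

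\subsection{The accelerating source}\label{s:first}

Let $\varsigma$ be the sign of $B(\zeta_1-\zeta)$. Define functions of $\ell$ by
\[
\eta=-\varsigma a\delta\log\Big(1-\frac{\ell^2}{\delta^2}\Big),\quad
\gamma=\mu\Big(\zeta+\frac\eta{2B}\Big)^{1/2},\quad
X_1'=\frac{L\eta'}{\ell},\quad h_1'=\eta X_1'+L\ell\gamma\gamma',
\]
with $X_1(0)=h_1(0)=0$. Inserting $\ell=\ell(z,\sigma)$, we set
\begin{equation}\label{ansatz}
X=X_1-\eta\sigma+\gamma z,\qquad h^\circ=\gamma^2h_*+\eta\gamma z-\tfrac12\eta^2\sigma+h_1 .
\end{equation}
For constant $\ell$ this is a Galilean boost and a dilation of the model. From now on $(z,\sigma)$ are the independent variables, and $\partial_x=\partial_X=X_z^{-1}\partial_z$. Let $q^\circ$ and $E^\circ$ be the quantities belonging to $h^\circ$.

\begin{lemma}\label{l:first}
On $\cG^+$ we have $\dist(q^\circ,I_0)\lesssim\delta$, $|q^\circ-\zeta|\lesssim\vartheta$, and
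\begin{gather*}
|X_z-\mu(q^\circ)^{1/2}|\lesssim a\vartheta,\qquad |X_{zz}|+|\cD X+h_X^\circ|\lesssim a\vartheta\rho^{1/2},\\
|q^\circ_x|\lesssim\rho\omega^2,\qquad |E^\circ-D(q^\circ)q_x^\circ|\lesssim a\vartheta\rho\omega^2 .
\end{gather*}
Moreover, $q^\circ=\zeta_1+\ord(\delta)$ where $|\sigma-T|+|z|/\delta\lesssim\tau_0$.
\end{lemma}

\begin{proof}
Differentiating \eqref{ansatz} and using \eqref{CH} gives
\begin{align*}
dX&=\gamma\,dz-\eta\,d\sigma+Y\,d\ell,\\
dh^\circ&=(\gamma u+\eta)\,dX+\big(\tfrac12(\gamma u+\eta)^2+\gamma^2u_z\big)\,d\sigma+J\,d\ell,
\end{align*}
where
\[
Y=\frac{\eta'}\ell(L-\ell\sigma)+\gamma'z,\qquad
J=\gamma\gamma'(2h_*-uz+\ell L)+\gamma\frac{\eta'}\ell\big(\ell(z+u\sigma)-uL\big).
\]
Since $\cD\ell=\ell_{zz}$, we obtain
\begin{equation}\label{ids}
\begin{gathered}
X_z=\gamma+Y\ell_z,\qquad h^\circ_X=\gamma u+\eta+J\ell_X,\qquad \cD X+h_X^\circ=Y\ell_{zz}+J\ell_X,\\
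-2BE^\circ=\gamma^2u_z+J\ell_{zz}(1-Y\ell_X)-\tfrac12(J\ell_X)^2 .
\end{gathered}
\end{equation}

We estimate the coefficients for $\Re z_0\ge0$; the other side is the same. Near the lens, $\delta-\ell_0=(\delta(\sigma-T)+z)/\sigma$ has small argument and modulus $\gtrsim\delta\tau_0/T$. Also $\ell-\ell_0=\ord(T^{-1/2})$. For large $T$ this gives
\[
|\delta-\ell|\asymp\frac{\delta|\sigma-T|+|z|}{|\sigma|},\qquad |L-\ell\sigma|\lesssim|z|+|\sigma|^{1/2}.
\]
Near $L+S$ we have $\ell=\ord(|\sigma|^{-1/2})$. In both cases, by the choice of $\tau_0$, the number $\zeta+\eta/(2B)$ is within $\ord(\delta)$ of $I_0$, along the whole segment from $0$ to $\ell$. Hence \eqref{ansatz} is well defined. This number equals $\zeta_1+\ord(\delta)$ in the region of the last assertion.

Furthermore, $|\eta'/\ell|+|\gamma'/\ell|\lesssim a/|\delta-\ell|$. Distinguishing between $|\sigma|\lesssim T$ and $|\sigma|\gg T$, we find
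\[
|\eta|\lesssim\vartheta,\qquad |Y|\lesssim a\vartheta|\sigma|/\omega,\qquad |\eta'|+|\gamma'|\lesssim a\vartheta\rho|\sigma| .
\]
Lemma \ref{l:H} gives $|J|\le C_\delta\log T\le a\vartheta\rho^{1/2}|\sigma|$ for large $T$. We insert these bounds into \eqref{ids} and use Cauchy's estimate. This yields the bounds for $X_{zz}$ and $\cD X+h^\circ_X$, and
\begin{gather*}
X_z=\gamma+\ord(a\vartheta),\qquad \mu(q^\circ)=\gamma^2+\ord(a\vartheta),\\
h^\circ_{XX}=u_z+\ord(a\vartheta\rho\omega^2),\qquad -2BE^\circ=\gamma^2u_z+\ord(a\vartheta\rho\omega^2).
\end{gather*}
The remaining assertions follow from \eqref{burgers}.
\end{proof}

\subsection{The improved approximation and its residual}\label{s:improved}

Let $\mu_0=\mu(\zeta)$ and $h=h^\circ+2\mu_0\log(1+w)$. The unknown is $Z=(w,V)$. We multiply the first equation of \eqref{mod} by $-B(1+w)/\mu_0$, and write the system as $\mathcal MZ=\cF(Z)$ with
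\[
\mathcal MZ=\Big(\cD w-w_{zz}+\frac B{\mu_0}l(q^\circ)V_x,\ V_x-A(q^\circ)V\Big).
\]
For right-hand sides we use the norm $\|F\|_j=\sup_{\cG_j}|F|/W$. We let $[Z]_j$ be the best constant for which \eqref{wnorm} and
\[
|V|+|V_z|\lesssim W,\qquad |\cD V|\lesssim aW
\]
hold on $\cG_j$.

\begin{lemma}\label{l:iter}
\textup{(i)} There are right inverses $\mathcal M_j^{-1}$ with $[\mathcal M_j^{-1}F]_{j+1}\lesssim\|F\|_j$.

\textup{(ii)} If $[Z]_j\le1/2$, then $\|\cF(Z)\|_j\lesssim a+[Z]_j^2$.
\end{lemma}

\begin{proof}
(i) Let $\|F\|_j\le1$. We first solve $V_z=X_z(A(q^\circ)V+F_2)$. Suppose that $B>0$; otherwise reverse the direction of integration. For $q$ near $I_0$ the matrix $A(q)$ is stable, so it has a quadratic Lyapunov function depending smoothly on $q$.

Each point of $O(\sigma)$ lies on a graph in $O(\sigma)$ of slope $\ord(\theta)$ which is eventually real. Along this graph the coefficient matrix is $\mu^{1/2}A$, evaluated at $\Re q^\circ$, up to $\ord(\theta+a)$. Moreover, $q^\circ$ varies at the rate $\ord(\delta^2)$. So the evolution decays at a uniform exponential rate. Since $W(z',\sigma)\lesssim W(z,\sigma)(1+|z-z'|)^C$, integration from $-\infty$ gives a holomorphic solution with $|V|+|V_z|\lesssim W$. The Cauchy estimate \eqref{cauchy} gives $|\cD V|\lesssim(M^{-1}+\delta)W$ on $\cG_{j+1}$. Now Lemma \ref{l:lin} provides $w$.

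(ii) Let $\hat h=2\mu_0\log(1+w)$ and $e=\cD X+h_X^\circ$. Then
\begin{equation}\label{Eform}
-2B(E-E^\circ)=\cD\hat h-e\hat h_X-\tfrac12\hat h_X^2,\qquad \cT=-\cD+(e+\hat h_X)\partial_X .
\end{equation}
Hence $-B(1+w)(E-Dq_x)/\mu_0$ equals $\cD w-w_{zz}$ plus
\begin{multline*}
\Big(1-\frac{\mu(q)}{X_z^2}\Big)w_{zz}+\frac{\mu(q)-\mu_0}{X_z^2}\frac{w_z^2}{1+w}
+\Big(\frac{\mu(q)X_{zz}}{X_z^3}-\frac e{X_z}\Big)w_z\\
-\frac{B(1+w)}{\mu_0}\big(E^\circ-D(q)q_x^\circ\big).
\end{multline*}
We have $|q-q^\circ|\lesssim\rho^{1/2}\lesssim\delta\vartheta$. So, by Lemma \ref{l:first} and \eqref{weights}, these terms are $\ord((a+[Z]_j^2)W)$. The terms $((1+w)l(q)-l(q^\circ))V_x$ and $(A(q)-A(q^\circ))V$ are $\ord([Z]_j^2W)$.

It remains to bound \eqref{Nbound}. The squares are $\ord(W'^2)=\ord(\delta W)$. Differentiating \eqref{Eform} and using $\cD w_z=\partial_z\cD w+u_zw_z$ gives
\[
|E_x|+|\cT E|+|\cT V|\lesssim|\partial_z\cD w|+|\cD^2w|+|\cD V|+\rho^{1/2}W'\lesssim aW .\qedhere
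\]
\end{proof}

The map $\cF$ is holomorphic. By (ii) and Cauchy's estimate, its Lipschitz constant on the ball $[Z]_j\le\sqrt a$ is $\ord(\sqrt a)$. Define
\[
Z_0=0,\qquad F_j=\cF(Z_j)-\mathcal MZ_j,\qquad Z_{j+1}=Z_j+\mathcal M_j^{-1}F_j .
\]
Then $F_{j+1}=\cF(Z_{j+1})-\cF(Z_j)$. For small $a$, induction gives
\begin{equation}\label{geom}
\|F_j\|_j+[Z_{j+1}-Z_j]_{j+1}\lesssim a2^{-j}.
\end{equation}
We now fix $a$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For real arguments put
\[
Z_\app=\sum_{j\ge0}\chi(\sigma-\sigma_{j+2})(Z_{j+1}-Z_j).
\]
Since $X_z\asymp1$, the map $z\mapsto x$ is a diffeomorphism of $\R$. Thus $Z_\app$ defines $\varphi$, $n$ and $\Psi_\app=(R+n)^{1/2}e^{i\varphi}$. Let $\Res$ be the residual of $\Psi_\app$ in \eqref{GL}, divided by $\Psi_\app$. Put $\tau_1=3\tau_0$, and let $(x_1,t_1)$ be the point with $\tau=\tau_1$, $z=\delta\tau_1$. Finally let $q_*=\varphi_x(x_1,t_1)$, so that $q_*=\zeta_1+\ord(\delta)$.

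\begin{lemma}\label{l:app}
Let $c_0=(\log2)/(2M)$. For $\tau\ge2\tau_0$ the following hold.
\begin{enumerate}
\item[\textup{(i)}] $\Res$ and each of its derivatives are $\ord(e^{-c_0\tau})$.
\item[\textup{(ii)}] The functions $\partial_x\Psi_\app/\Psi_\app-iq^\circ$ and $|\Psi_\app|^2-1+(q^\circ)^2$, and each of their derivatives, are $\ord(\rho^{1/2}\omega)$. Also $|\nabla_{x,t}q^\circ|\lesssim\rho\omega^2$.
\item[\textup{(iii)}] Within a distance $T/C_\delta$ of $(x_1,t_1)$ we have $|\nabla q|+|E|+|n|+|n_x|\le C_\delta/T$.
\item[\textup{(iv)}] For fixed $T$ and every $m$, $\|(\Psi_\app-\Psi_\zeta)(\cdot,t)\|_{H^m}\to0$ as $t\to-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma_{j+2}\le\sigma\le\sigma_{j+3}$ we have $Z_\app=Z_j+\chi(\sigma-\sigma_{j+2})(Z_{j+1}-Z_j)$ and $2^{-j}\lesssim e^{-c_0\tau}\lesssim1/\sigma$. Every such real point is the center of a polydisc of radius $1/2$ in $\cG_{j+1}$. So \eqref{geom} controls all derivatives of the residual of \eqref{mod}, and therefore of \eqref{polar}. The residual of \eqref{GL} is a combination of the latter and its $x$-derivative. This proves (i).

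Assertion (ii) follows in the same way from the bounds on $Z_j$, Lemma \ref{l:first} and $q^\circ_t=E^\circ_x-2Bq^\circ q^\circ_x$. In the region of (iii) we have $\rho+1/d\le C_\delta/T$. Hence $W'\le C_\delta/T$ there, which gives (iii).

In (iv) constants may depend on $T$. For large $\sigma$ we have $1/2\le H\le1$, $\rho\asymp1/\sigma$ and $|h_*|+|\ell|\lesssim\sigma^{-1/2}\omega^2$. Consequently $h^\circ$, $q-\zeta$, $n$ and their $x$-derivatives are $\ord(\sigma^{-1/2}\omega)$, and they tend to zero in $L^2$. It remains to consider $w$ itself. On the real axis $d\gtrsim1+\dist(z,\{0,\pm L\})$, which gives $\|W(\cdot,\sigma)\|_{L^{4/3}}\lesssim\sigma^{-23/24}$. By \eqref{CH} and the $L^{4/3}$-$L^2$ bound for the heat semigroup,
\[
\|(w_{j+1}-w_j)(\cdot,\sigma)\|_{L^2}\lesssim2^{-j}\int_T^\sigma(\sigma-\sigma')^{-1/8}\sigma'^{-23/24}\,d\sigma'\lesssim2^{-j}\sigma^{-1/12}.\qedhere
\]
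\end{proof}

\subsection{The Carleman estimate}\label{s:carl}

The function $\Psi_\app(1+v)$ solves \eqref{GL} if and only if
\begin{equation}\label{err}
\cP v=-(1+v)\Res-(1+i\beta)|\Psi_\app|^2\big(v^2+2|v|^2+v|v|^2\big),
\end{equation}
where
\[
\cP v=v_t-(1+i\alpha)\Big(v_{xx}+2\frac{\partial_x\Psi_\app}{\Psi_\app}v_x\Big)+(1+i\beta)|\Psi_\app|^2(v+\bar v).
\]
We regard $\cP$ as a real $2\times2$ system. Fix $s\in(0,c_0/4)$ as in Lemma \ref{l:spec}(i), for an interval slightly larger than $I_0$. Fix $K=2\Lambda+2$, with $\Lambda$ from \eqref{lip} for data bounded by $2$. Neither number depends on $\delta$. For arbitrarily large $\tau_2$ we work on the trapezoid
\[
Q=\{(x,t):\tau_1<\tau<\tau_2,\ |x-x_1|<K(\tau-\tau_1+\log T)\}.
\]
No constant will depend on $\tau_2$.

Let $x_s(\tau)$ be the position of the source $z=0$, and let $y=x-x_s(\tau)$. Then $|y|\asymp|z|$. By Lemma \ref{l:first}, $X_\sigma(0,\sigma)=\cD X(0,\sigma)$ is bounded on $\sigma_0+S$, with imaginary part $\ord(\delta)$. The gradient estimate for harmonic functions gives $|x_s'|\lesssim1$ and $|x_s''|\lesssim\delta/\tau$ for $\tau\ge2\tau_0$. In particular, $|y|\lesssim\tau$ on $Q$.

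Let $g_1,g_2$ be even functions with $g_1''(p)=(1+p^2)^{-1/2}$, $g_2''(p)=(1+p^2)^{-1}$ and $g_i(0)=0$. We define
\[
\Phi=-s\tau+\delta^{3/2}\tau\,g_1\Big(\frac y{\delta\tau}\Big)+\delta^{-1/2}g_2(\delta y)+\mathrm{const},\qquad \Phi(x_1,t_1)=0,
\]
and $\Theta=\Phi_{xx}$. Where $|y|\lesssim\tau$, we have
\begin{equation}\label{Phi}
\begin{gathered}
\nabla_{x,t}\Phi=(0,s)+\ord(\delta^{1/2}|\log\delta|),\\
\delta^{1/2}\Theta\asymp\frac1{\tau+|y|/\delta}+\frac1{(|y|+1/\delta)^2}\gtrsim\rho\omega^2,\qquad
\frac{\delta^{1/2}}\tau\lesssim\Theta\lesssim\delta^{3/2}.
\end{gathered}
\end{equation}
Thus the gradient of $\Phi$ is almost constant, while its convexity dominates the variation of the coefficients of $\cP$.

\begin{lemma}\label{l:carl}
If $\delta$ is small and $T$ is large, then $\|\Theta^{1/2}e^\Phi\psi\|_{L^2}\lesssim\|e^\Phi\cP^*\psi\|_{L^2}$ for all $\psi\in C_c^\infty(Q)$.
\end{lemma}

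\begin{proof}
Write $\cP_\Phi=e^\Phi\cP^*e^{-\Phi}$ and $\|\psi\|_1=\|\psi\|+\|\psi_x\|$, with $L^2$-norms.

\textbf{a) Localization.} Let $R_0$ be large. Take a point of $Q$, let $\hbar^2$ be the value of $\Theta$ there, and let $p\in\R^2$ be the space-time coordinate centered at this point. Below, $o(1)$ refers to $\delta\to0$ with $R_0$ fixed and $T\ge T(\delta)$. By \eqref{Phi}, the radius $R_0/\hbar$ is $o(1)$ times both $|y|+1/\delta$ and $|y|+\delta\tau$.

The Hessian of $\Phi$ is the sum of two nonnegative matrices of rank one and of the entry $-\Phi_yx_s''=o(\Theta)$. The directions of these matrices in the $(x,\tau)$-plane are $(1,-x_s'-y/\tau)$ and $(1,-x_s')$. Hence on the ball $|p|\le R_0/\hbar$ we have $\Theta\asymp\hbar^2$ and
\[
\nabla\Phi(p)=\nabla\Phi(0)+\hbar^2\cQ p+o(\hbar),\qquad \cQ=\cQ^{\mathsf T}\ge0,\quad \operatorname{tr}\cQ\asymp1 .
\]
By Lemma \ref{l:app}(ii) and \eqref{Phi}, the coefficients of $\cP^*$ differ on this ball by $o(\hbar)$ from those of $(\partial_t-\cL_q)^*$, where $q=q^\circ(0)$. Let $\Pi(\nabla)$ be the latter operator with $\nabla$ replaced by $\nabla-\nabla\Phi(0)$. For $\psi$ supported in the ball,
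\begin{equation}\label{frozen}
\cP_\Phi\psi=\Pi(\nabla)\psi-\hbar^2\sum_{i=1}^2(\cQ p)_i(\partial_i\Pi)(\nabla)\psi+o(\hbar)\|\psi\|_1\quad\text{in }L^2 .
\end{equation}

\textbf{b) The symbol.} By Lemma \ref{l:spec}(i) and the implicit function theorem, $\det\Pi(i\xi)$ has finitely many zeros $\xi_j\in\R^2$. They are uniformly bounded and separated, and at each of them $0$ is a simple eigenvalue. Let $e_j$ and $l_j$ be right and left null vectors with $|e_j|=l_je_j=1$. The vector $n_j=(l_j\partial_i\Pi(i\xi_j)e_j)_{i=1,2}\in\C^2$ is the gradient of the vanishing eigenvalue, which is $-(i\lambda_+',1)+o(1)$. Since $\Re\lambda_+'\neq0$, the real and imaginary parts of $n_j$ are uniformly linearly independent. Therefore $\bar n_j\cdot\cQ n_j\gtrsim1$. Together with parabolicity for large $\xi$, this independence also gives
\[
|\Pi(i\xi)v|\gtrsim\min\{1,\min_j|\xi-\xi_j|\}\,(1+|\xi|)\,|v| .
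\]

\textbf{c) The local estimate.} We claim that $\|\cP_\Phi\psi\|\gtrsim\hbar\|\psi\|_1$, with a constant independent of $R_0$. We may assume that $\|\psi\|_1=1$ and $\|\cP_\Phi\psi\|\le\hbar$. Then $\|\Pi(\nabla)\psi\|\lesssim R_0\hbar$ by \eqref{frozen}. Let $\psi_j$ be a smooth frequency cutoff of $\psi$ to $|\xi-\xi_j|\lesssim\hbar^{2/3}$. By b),
\[
\Big\|\psi-\sum_j\psi_j\Big\|_1=o(1),\qquad \psi_j=e^{i\xi_j\cdot p}f_je_j+\ord(\hbar^{2/3}),\qquad f_j:=e^{-i\xi_j\cdot p}\,l_j\psi_j .
\]
In particular, $\sum_j\|f_j\|\gtrsim1$.

Apply the cutoff and $l_j$ to \eqref{frozen}, and expand the symbols at $\xi_j$. The Fourier multipliers which occur have commutators of norm $\ord(\hbar^{-2/3})$ with Lipschitz functions. So, at the cost $\ord(\hbar^{4/3})$, we may commute them with $\hbar^2p$. At the same cost we may replace $p$ in the remainders by a Lipschitz function of size $\ord(R_0/\hbar)$ which equals $p$ on the ball. All remainders are then $\ord(R_0\hbar^{4/3})$, and we obtain
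\[
\|\cP_\Phi\psi\|\gtrsim\|\mathcal B_jf_j\|-o(\hbar),\qquad \mathcal B_j=n_j\cdot(\nabla-\hbar^2\cQ p).
\]
Since $[\mathcal B_j^*,\mathcal B_j]=2\hbar^2\,\bar n_j\cdot\cQ n_j$, we have $\|\mathcal B_jf_j\|\gtrsim\hbar\|f_j\|$. The claim follows.

\textbf{d) Summation.} The radii $R_0\Theta^{-1/2}$ vary slowly. So there is a partition $\sum\chi_i^2=1$ subordinate to such balls, with bounded overlap and $|\nabla^k\chi_i|\lesssim(\Theta^{1/2}/R_0)^k$. Summing the squares of the estimates for $\chi_i\psi$ yields
\[
\|\Theta^{1/2}(\psi,\psi_x)\|\lesssim\|\cP_\Phi\psi\|+R_0^{-1}\|\Theta^{1/2}(\psi,\psi_x)\| .
\]
We choose $R_0$ large and then $\delta$ small.
\end{proof}

Put $\|f\|_*=\|\Theta^{-1/2}e^{-\Phi}f\|_{L^2(Q)}$. By Lemma \ref{l:carl}, the functional $e^\Phi\cP^*\psi\mapsto\langle f,\psi\rangle$ has norm $\ord(\|f\|_*)$. The Riesz theorem gives a solution $v=\mathcal Sf$ of $\cP v=f$ in $Q$, linear in $f$, with $\|e^{-\Phi}v\|_{L^2(Q)}\lesssim\|f\|_*$. Let $Q'$ consist of the points of $Q$ at distance more than $1$ from $\partial Q$. Interior parabolic regularity, and the embedding $H^{2,1}\subset L^\infty$ in one space dimension, give
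\begin{equation}\label{S}
\|e^{-\Phi}\mathcal Sf\|_{L^2\cap L^\infty(Q')}\lesssim\|f\|_* .
\end{equation}

\subsection{The error estimates}\label{s:error}

We translate $(x_1,t_1)$ to the origin, so that $t=\tau_1-\tau$. Let $\epsilon_0=1/100$. By \eqref{Phi}, for small $\delta$,
\[
2st-\epsilon_0\log T\le\Phi\le st/2+\epsilon_0\log T\qquad\text{on }Q .
\]
We fix $\delta$ so small that, in addition, $|q_*-\zeta_1|$ is as small as required below.

For part (i) of the theorem let $v_1=0$. For part (ii) we plant a small, rapidly growing mode. Let $R_*=1-q_*^2$, which is then small. At $k=-q_*$ the symbol of $\cL_{q_*}$ is $\operatorname{diag}(1+i\alpha,-3(1-i\alpha))+\ord(R_*)$. So $v_t=\cL_{q_*}v$ has a solution
\[
v_1=T^{-3/4}\Big(e^{-iq_*x+\lambda t}+\overline{c_*e^{-iq_*x+\lambda t}}\Big),\qquad
\lambda=1+i\alpha+\ord(R_*),\quad c_*=\ord(R_*).
\]
By Lemma \ref{l:app}(iii), and because the coefficients of $\cP$ are bounded,
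\[
|\cP v_1|\le C_\delta T^{-7/4}(1+|x|+|t|)e^{t/2}\qquad\text{on }Q .
\]

Let $\mathcal R(v)$ be the right-hand side of \eqref{err}. We solve
\[
v_2=\mathcal S\big[\mathbf 1_{Q'}\big(\mathcal R(v_1+v_2)-\cP v_1\big)\big]
\]
in the ball $\|e^{-\Phi}v_2\|_{L^2\cap L^\infty(Q')}\le T^{-1+3\epsilon_0}$. We have $\Theta^{-1/2}\le C_\delta(T+|t|)^{1/2}$, $|v_1|^2\lesssim T^{-3/2}e^{t}$ and $4s<c_0<1/2$. Hence $\|\mathcal R(v_1)-\cP v_1\|_*\le T^{-1+2\epsilon_0}$ for large $T$. On the ball,
\begin{equation}\label{v2}
|v_2|\le T^{-9/10}e^{st/2}.
\end{equation}
By \eqref{S}, the Lipschitz constant of the map on the ball is at most
\[
C\sup_Q\Theta^{-1/2}\big(|v_1|+T^{-9/10}e^{st/2}+|\Res|\big)\le C_\delta T^{-1/4}.
\]
So for large $T$ there is a fixed point, and $\Psi^\sharp=\Psi_\app(1+v_1+v_2)$ is a smooth solution of \eqref{GL} on $Q'$.

We now pass to the whole line. Let $\chi_Q$ be a smooth cutoff with bounded derivatives which vanishes within distance $2$ of the lateral boundary of $Q$ and equals $1$ at distance more than $3$ from it. At the time $\tau=\tau_2-2$ we prescribe
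\[
\Psi=\Psi_\zeta+\chi_Q(\Psi^\sharp-\Psi_\zeta).
\]
The perturbation is smooth and compactly supported. By Lemma \ref{l:app}(iv), \eqref{v2} and interior regularity, its $H^m$-norm tends to zero as $\tau_2\to\infty$. After a shift of time and a constant phase rotation, it is the perturbation $v_0$ of the theorem.

The function $\chi_Q(\Psi-\Psi^\sharp)$ solves a complex heat equation with a bounded potential. The source terms are bounded functions and $x$-derivatives of bounded functions. They and the initial condition are supported where $|x|\ge K(|t|+\log T)-C$. The Duhamel estimate behind \eqref{lip}, together with $K>\Lambda+1$, gives
\begin{equation}\label{compare}
|\chi_Q(\Psi-\Psi^\sharp)|\lesssim T^{-K}e^{|x|}\qquad\text{at }t=-2 .
\end{equation}
By Lemma \ref{l:app}(iii) and \eqref{v2} we have, up to a constant phase factor,
\begin{equation}\label{top}
\Psi^\sharp=\Psi_{q_*}\big(1+v_1+\ord(T^{-9/10})\big)\qquad\text{for }t=-2,\ |x|\le\tfrac K2\log T .
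\end{equation}
The phase factor can be removed by a bounded translation. Since $q_*=\zeta_1+\ord(\delta)$, part (i) follows by taking $\delta$ small, then $T$ large, and then $\tau_2$ large.

\subsection{The phase slip}\label{s:slip}

In this subsection the constants $C$ depend only on $\alpha,\beta$, and $o(1)$ refers to $T\to\infty$. Extend the error term in \eqref{top} continuously to $\R$ with the same bound. Let $\Psi^\flat=\Psi_{q_*}(1+v_1+v_3)$ be the solution with these data at $t=-2$. By \eqref{compare} and \eqref{lip},
\[
\Psi-\Psi^\flat=\ord(T^{\Lambda-K/2})=o(1)\qquad\text{for bounded }x\text{ and }-2\le t\le\log T .
\]

In the variable $\Psi_{q_*}v$, the equation $v_t=\cL_{q_*}v$ is a complex heat equation with potential $1+\ord(R_*)$. Hence $\|e^{t\cL_{q_*}}\|_{L^\infty\to L^\infty}\le Ce^{(1+CR_*)t}$. The nonlinear terms are bounded by $CR_*|v|^2$ for $|v|\le5$. Let $\mathfrak a(t)=T^{-3/4}e^{t\Re\lambda}$. As long as $\|v_3\|_\infty\le\mathfrak a\le2$, we have
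\[
\|v_3(t)\|_\infty\le\ord(T^{-9/10})e^{(1+CR_*)t}+CR_*\int_{-2}^te^{(1+CR_*)(t-t')}\mathfrak a(t')^2\,dt'
\le\big(o(1)+CR_*\big)\mathfrak a(t),
\]
provided $R_*$ is small. By continuity this bound holds until $\mathfrak a=2$, which happens before $t=\log T$. Up to that time and for bounded $x$,
\[
\Psi/\Psi_{q_*}=1+T^{-3/4}e^{-iq_*x+\lambda t}+\ord(R_*)+o(1).
\]
The explicit part has a zero $(x_0,t_0)$ with $\mathfrak a(t_0)=1$ and $|x_0|\le\pi/q_*$. It equals $1-e^{-iq_*(x-x_0)+\lambda(t-t_0)}$. On a small circle about this zero it has winding number $\pm1$ and modulus at least $c$, where the radius and $c$ depend only on $\alpha$. For small $R_*$ and large $T$, $\Psi$ has the same winding number on this circle. This proves part (ii). \qed

\section{Discussion}\label{s:disc}

\subsection{Large rings and random data}

Suppose that all wave numbers in $[\zeta,1)$ are regular, and take $v_0$ from Theorem \ref{t:key}(ii). By \eqref{lip}, the periodic extension of $v_0$ produces a phase slip on every sufficiently long ring whose length is a multiple of $2\pi/\zeta$. This does not contradict \eqref{super}. A bifurcation analysis fixes the ring and then approaches the threshold, whereas we fix the wave number first.

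Small noise has the same effect on the line. Let
\[
\Psi(x,0)=\Psi_\zeta(x,0)\Big(1+\sum_{j\in\mathbb Z}w_j(x-j)\Big),
\]
where the $w_j$ are independent and identically distributed, and the support of their law is the closed ball of radius $\varepsilon$ in $C_0((-1,1),\C)$. Split a sufficiently small $v_0/\Psi_\zeta(\cdot,0)$ with a partition of unity. By \eqref{lip}, an event of positive probability which involves only finitely many $w_j$ forces a phase slip in a fixed disc. By the law of large numbers there is a deterministic time before which, almost surely, a positive number of phase slips per unit length has occurred.

This includes the parameters $(\alpha,\beta)=(3.5,-0.5)$, at which phase chaos with conserved winding number is reported in \cite{BTB}. There $\nu_1<0$ and $\nu_2>1/12$. So $0<y<p<1$ implies $P>y(3\nu_2-p(1-p))>0$, and all $q\in(0,1)$ are regular. Our construction involves the ratio of scales $T/\tau_0$, which is exponentially large in $1/\delta$. It therefore says nothing about what is seen in simulations of practical size.

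\subsection{Cases which remain open}

If an exceptional wave number lies in $(\zeta,1)$, we prove that all of $I$ is reached, but not that a phase slip occurs. At such a wave number a band of unstable modes typically appears, or two bands merge, and the transversality in Lemma \ref{l:carl} is lost. We also do not treat wave trains which are unstable to short waves only. The case $\zeta=0$ is excluded because $A(0)$ has imaginary eigenvalues, and the case $\alpha=\beta$ because the Burgers nonlinearity vanishes. Finally, we have no sharp estimate for the time of the first phase slip.

\appendix
\section{Estimates for the Burgers model}

\subsection{Proof of Lemma \ref{l:H}}

The numbers $\xi_\pm=(L\mp z)/(2\sqrt\sigma)$ lie within $\ord(c_1)$ of the double sector $|\arg(\pm\xi)|\le5\theta$. For small $\theta$ and $c_1$, $\erfc$ has no zeros there. With $\mathfrak e=-(\log\erfc)'$, its classical asymptotics give
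\begin{equation}\label{erfc}
\begin{aligned}
|\erfc\xi|&\asymp|e^{-\xi^2}|/(1+|\xi|),&\quad \mathfrak e(\xi)&=2\xi+\ord((1+|\xi|)^{-1})&\quad&(\Re\xi\ge-1),\\
|\erfc\xi|&\asymp1,& \mathfrak e(\xi)&=\ord(e^{-|\xi|^2/2})&&(\Re\xi\le1),
\end{aligned}
\end{equation}
and $\mathfrak e'$ is bounded. Put $\Xi=|z|(L+|z|)/|\sigma|$. Since $\rho^{-1/2}\le\min\{|\sigma|^{1/2},|z|+|\sigma|/L\}$, we obtain $|H_-/H_+|\lesssim e^{-c\Xi}$. This gives $|H|\asymp|H_+|$ when $\Xi$ exceeds an absolute constant $C_1$. For $\Xi\le C_1$ we write
\[
\log\frac{H_+}{H_-}=\int_0^z\frac{\mathfrak e(\xi_+)+\mathfrak e(\xi_-)}{2\sqrt\sigma}\,dz' .
\]
The integral of the modulus is bounded in terms of $C_1$. The imaginary part of the integral tends to zero with $\theta$ and $c_1$. Thus $\Re(H_-/H_+)>0$, and again $|H|\asymp|H_+|$.

Let $u_\pm=2\partial_z\log H_\pm=\pm\sigma^{-1/2}\mathfrak e(\xi_\pm)$. Then
\begin{align*}
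\ell-u_+&=-\frac{H_-}H(u_++u_-)=\ord\Big(\frac{|z|}{|\sigma|}e^{-c\Xi}\Big)=\ord\Big(\frac{\omega^5}{L+|\sigma|^{1/2}}\Big),\\
u-\ell&=\frac{2H_-}Hu_-=\ord\Big(\frac{L+|z|+|\sigma|^{1/2}}{|\sigma|}e^{-c\Xi}\Big).
\end{align*}
The last expression is bounded by a multiple of each of $\rho^{1/2}\omega^4$, $1/|z|$ and $(|\sigma|^{1/2}+|L-z|)/|\sigma|$. Together with \eqref{erfc}, this proves the bounds for $u-\ell_0$ and $\ell-\ell_0$. Cauchy's estimate for $\ell-u_+$ and \eqref{weights} give the bound for $\ell_z$.

Finally, we use
\begin{align*}
2h_*-uz+\ell L&=2h_*+\ell(L-z)-(u-\ell)z,\\
\ell(z+u\sigma)-uL&=u(\sigma\ell-L+z)-(u-\ell)z .
\end{align*}
By \eqref{erfc}, $2h_*=-\ell_0(L-z)+\ord(\log T)$, which bounds the first line. Near the lens, $\sigma\ell-L+z=\sigma(\ell-\ell_0)$ and $|u\sigma|\lesssim|\sigma|^{1/2}+|L-z|$. Near $L+S$, $|u|+|\ell|\lesssim(|\sigma|^{1/2}+|L-z|)^{-1}$. In both cases the second line is bounded. \qed

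\subsection{Cauchy estimates in time}

Let $z=z_0+\Delta$ with $z_0\in\Sigma(\sigma)$ and $|\Delta|<1$. If $z_0\neq L$ is in the lens, define $z_0(p)$ by keeping $\sigma z_0/(L-z_0)$ fixed while $\sigma$ is replaced by $\sigma+p$. If $z_0\in L+S$, put $z_0(p)=z_0$. For $\Re z_0<0$ use the symmetry. Then $z_0(p)\in\Sigma(\sigma+p)$ and $|z_0'|\lesssim\delta$.

If $\sigma\in\sigma_j+M/2+S$, the holomorphic disc
\begin{equation}\label{disc}
p\mapsto(z_0(p)+\Delta,\sigma+p),\qquad |p|\le cM,
\end{equation}
lies in $\cG_j$. Since $\delta M\le1$, all weights vary by bounded factors on it. Thus every holomorphic $F$ with $|F|\lesssim W$ on this disc satisfies, at $(z,\sigma)$,
\begin{equation}\label{cauchy}
|\cD F|\lesssim W/M+\delta|F_z| .
\end{equation}

\subsection{Proof of Lemma \ref{l:lin}}

Let $G$ be the heat kernel. We have $w=\int_{\sigma_j}^\sigma\cK f\,d\sigma'$ along the straight segment, where
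\[
\cK f(z)=\int_\R G(z-z',\sigma-\sigma')\frac{H(z',\sigma')}{H(z,\sigma)}f(z',\sigma')\,dz' .
\]
The bounds below show that $w$ is holomorphic. It solves the equation for real arguments, and hence everywhere. In this proof we write $t=|\sigma-\sigma'|$, so that $|\sigma|\asymp|\sigma'|+t$.

By symmetry we consider $z_0\in\Sigma(\sigma)$ with $\Re z_0\ge0$. If $z_0$ is in the lens (Case I), put
\[
z_*=L+(z_0-L)\frac{\sigma'}\sigma,\qquad \sigma_*=\frac{\sigma'(\sigma-\sigma')}\sigma,\qquad \rho_*=\rho(z_*,\sigma').
\]
Then $\sigma'z_*/(L-z_*)=\sigma z_0/(L-z_0)+\sigma-\sigma'$, so $z_*$ is in the lens of $\Sigma(\sigma')$. Also
\begin{equation}\label{zstar}
|z_*|\asymp(|z_0||\sigma'|+Lt)/|\sigma| .
\end{equation}
If $z_0\in L+S$ (Case II), put $z_*=z_0$, $\sigma_*=\sigma-\sigma'$ and $\rho_*=1/|\sigma'|$. In both cases let $r_*=|\sigma_*|^{1/2}\le\sqrt t$, $d_*=d(z_*,\sigma')$, and
\[
\mathcal I=\omega(z_0,\sigma)\,\vartheta(\sigma')\big(\rho_*+\rho_*^{2/3}(d_*+r_*)^{-2/3}\big).
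\]

\textbf{a) The bound $|\cK f(z_0)|\lesssim\mathcal I$.} Since $H$ is even,
\begin{equation}\label{fold}
\cK f(z)=\int_\Gamma k(z,z')\Big(f(z',\sigma')+e^{-zz'/(\sigma-\sigma')}f(-z',\sigma')\Big)\,dz',
\end{equation}
where $k$ is the kernel of $\cK$ and $\Gamma$ runs from $0$ to $+\infty$ in $\Sigma(\sigma')$. For $z=z_0$ the exponential is bounded by $e^{-|z_0||z'|/(2t)}$.

We take for $\Gamma$ the graph of the constant $\Im z_*$, truncated at the heights $\pm\max\{y_\pm-r_*,y_\pm/2\}$. In Case I we continue along the real axis beyond $L$. This graph has slope $\ord(\theta)$ and passes within $r_*$ of $z_*$. On it,
\[
d(z',\sigma')\gtrsim\min\{r_*,\dist(\Re z',\{0,L\})\},\qquad d(z',\sigma')\ge d_*-|z'-z_*| .
\]
With $\upsilon=|z'-z_*|/r_*$, these two bounds imply
\begin{equation}\label{avg}
\int_\Gamma r_*^{-1}e^{-c\upsilon^2}d(z',\sigma')^{-2/3}\,|dz'|\lesssim(d_*+r_*)^{-2/3}.
\end{equation}

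Consider Case I with $\Re z'\le L$. We have the identity
\[
\frac{(z_0-z')^2}{\sigma-\sigma'}+\frac{(L-z')^2}{\sigma'}-\frac{(L-z_0)^2}\sigma=\frac{(z'-z_*)^2}{\sigma_*}.
\]
The quotient of the algebraic factors in \eqref{erfc} is $\ord(|\sigma/\sigma'|^{1/2}(1+\upsilon))$. Hence $|k|\lesssim r_*^{-1}e^{-c\upsilon^2}$. By \eqref{zstar}, $|z_*|+|\sigma'|/L\gtrsim r_*$, and for large $T$ also $\delta|\sigma'-T|\ge r_*$. Thus $\rho(z',\sigma')\lesssim\rho_*(1+\upsilon)^2$, and \eqref{avg} gives the claim for this part of $\Gamma$.

In Case I with $z'=L+y$, $y>0$, we have $|H(z',\sigma')|\lesssim1$, $\rho(z',\sigma')\lesssim1/|\sigma'|$ and $d(z',\sigma')\gtrsim y$. Put $\upsilon_0=|L-z_*|/r_*$ and $y_0^{-1}=t^{-1/2}+|L-z_0|/t$. Expanding the exponent, all of whose terms have small argument, gives
\[
|k|\lesssim y_0^{-1}\exp\big(-c(\upsilon_0^2+y/y_0+y^2/t)\big).
\]
We have $y_0^{-1}\lesssim(1+\upsilon_0)/r_*$ and $d_*\lesssim1+\upsilon_0r_*$. Since also $d\ge1$, this part contributes $\ord(\mathcal I)$.

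In Case II, $|k|\lesssim r_*^{-1}e^{-c\upsilon^2}|H(z',\sigma')|$ and $\omega(z',\sigma')\lesssim\omega(z_0,\sigma)(1+\upsilon)$. For $|z'|\ge L/2$ we have $\rho(z',\sigma')\lesssim\rho_*$. For $|z'|\le L/2$ we have $\rho(z',\sigma')\lesssim\rho_*(1+L^2/|\sigma'|)$, and the extra factor is absorbed by $|H|\lesssim e^{-cL^2/|\sigma'|}$. So \eqref{avg} applies again.

\textbf{b) Extension to discs.} Let $t\ge1$ and $|\Delta|\le\min\{2\sqrt t,c_1\rho^{-1/2}\}$, with $\rho=\rho(z_0,\sigma)$. We have $z_0-z_*=-(\sigma-\sigma')\ell_0(z_0)$ and $u=\ell_0+\ord(\rho^{1/2})$. Therefore
\[
|k(z_0+\Delta,z')|\le|k(z_0,z')|\exp\big(C(1+|z'-z_*|/\sqrt t)\big).
\]
The reflected term in \eqref{fold} gains the further factor $e^{|\Delta||z'|/t}$. If $|\Delta|\le|z_0|/2$, this is absorbed by $e^{-|z_0||z'|/(2t)}$. Otherwise $|z_0|\le2|\Delta|\lesssim|\sigma|/L$, and $|z_*|\lesssim|z_0|+Lt/|\sigma|$ gives $|\Delta||z'|/t\lesssim1+|z'-z_*|/\sqrt t$. The Gaussian factors in a) absorb these losses. So $|\cK f(z_0+\Delta)|\lesssim\mathcal I$.

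For $t\le1$ and $z\in O(\sigma)$ we do not fold the integral. We move the contour to a graph of slope $\ord(\theta)$ in $O(\sigma')$ which passes within $\ord(\sqrt t)$ of $z$. Since the gradient of $\log H$ is bounded, $|\cK f|\lesssim W(z,\sigma)$ on the disc of radius $\sqrt t$ about $z$.

\textbf{c) Integration in $\sigma'$.} We claim that
\begin{equation}\label{intI}
\int\mathcal I\,|d\sigma'|\lesssim\omega .
\end{equation}
We have $r_*^{-2}\lesssim1/|\sigma'|+1/t$ and $\rho_*\ge1/|\sigma'|$. So it suffices to bound the integral of $\vartheta(\sigma')(\rho_*+\rho_*^{2/3}t^{-1/3})$. By \eqref{zstar},
\[
\rho_*\lesssim\frac1{|\sigma'|}+\frac1{|\sigma'-T|+Tt/|\sigma|}+\frac1{(Lt/|\sigma|+|\sigma'|/L)^2}.
\]
The first term gives a bounded contribution, thanks to the factor $\vartheta(\sigma')$. The second is $\ord(1/|\sigma'|)$ for $|\sigma'|\ge2T$. The rest of the segment has length $\ord(t_0)$, with $t_0=\min\{|\sigma-T|,T\}$, and there the second term is $\ord(1/t_0)$. The third term is $\ord(1/|\sigma'|)$ if $|\sigma|\ge L^2$. Otherwise it is $\ord(t_1^{-1}(1+t/t_1)^{-2})$, with $t_1=|\sigma|^2/L^2$. All these contributions are bounded, which proves \eqref{intI}.

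For $t\le c/\rho$ we have $|\sigma'|\asymp|\sigma|$, and \eqref{zstar} gives $\rho_*\lesssim\rho$. Also $d_*\gtrsim d$, because the affine map $z_0\mapsto z_*$ sends the lens into the lens, and $L+S$ to itself. So for $z\in O(\sigma)$ and $t\le c/\rho$,
\[
|\cK f|\lesssim\vartheta\omega\big(\rho+\rho^{2/3}(d+\sqrt t)^{-2/3}\big)
\]
on the disc of radius $c\min\{\sqrt t+d-1,\rho^{-1/2}\}$ about $z$. For $t\ge c/\rho$ we have $|\cK f|\lesssim\mathcal I$ on the disc of radius $c\rho^{-1/2}$. We apply Cauchy's estimate and integrate, using \eqref{intI} and $\rho\log(1+1/(\rho d^2))\lesssim(\rho/d)^{2/3}$. On $\cG_j$ this yields
\begin{equation}\label{pre}
|w|\lesssim\omega,\qquad |w_z|\lesssim\rho^{1/2}\omega,\qquad |w_{zz}|\lesssim W'\Big(1+\log_+\frac1{d-1}\Big).
\end{equation}

\textbf{d) The gain of the factor $a$.} Let $g=\cD w=w_{zz}+f$ and $\sigma\in\sigma_j+M/2+S$. We have
\begin{equation}\label{comm}
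\cD w_z=g_z+u_zw_z,\qquad \cD w_{zz}=g_{zz}+2u_zw_{zz}+u_{zz}w_z .
\end{equation}
The term $u_zw_z$ is $\ord(\delta W)$ everywhere, and the other commutator terms are $\ord(\delta W)$ on $\Sigma(\sigma)$.

Suppose first that $d\ge1/a$. Cauchy's estimate in $z$ and \eqref{weights} give
\[
|g|\lesssim W',\qquad |g_z|+|g_{zz}|\lesssim W'(d^{-1}+\rho^{1/2})\lesssim aW .
\]
Then $\cD g=\cD w_{zz}+\cD f=\ord(aW)$ by \eqref{comm} and \eqref{cauchy}.

Now suppose that $d\lesssim1/a$. Then $W'\lesssim W$ by \eqref{weights}. At such points of $\Sigma(\sigma)$, \eqref{cauchy} applied to $w_{zz}$ and \eqref{comm} give $|g_{zz}|\lesssim a^3W$. Each such point $z_0$ can be joined within $\Sigma(\sigma)$, by a path of length $\ord(1/a)$, to a point with $d\ge1/a$. Along the path $W\lesssim a^{-2/3}W(z_0)$, and at its end $W\lesssim W(z_0)$. Integration gives $|g_z(z_0)|\lesssim aW$.

It remains to pass to $z_0+\Delta$ with $|\Delta|<1$. Let $\hat w(\Delta,p)$ be the restriction of $w$ to the discs \eqref{disc}. By \eqref{pre} and Cauchy's estimate in $p$,
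\[
|\partial_\Delta^2\partial_p\hat w(\Delta,0)|\lesssim\frac WM\log\frac2{1-|\Delta|}.
\]
This is integrable along radii. Hence $\partial_\Delta\partial_p\hat w=\cD w_z+(u+z_0')w_{zz}$ differs from its value at $\Delta=0$ by $\ord(W/M)$. By \eqref{comm},
\[
|g_z|\lesssim aW+\delta|w_{zz}|\qquad\text{at }z_0+\Delta .
\]
A second integration, using \eqref{pre}, gives $|g|\lesssim W$. It follows that $|w_{zz}|\le|g|+|f|\lesssim W$, and so $|g_z|\lesssim aW$. Finally, for $\sigma\in\sigma_{j+1}+S$ these bounds hold on the whole disc \eqref{disc}, and \eqref{cauchy} gives $|\cD g|\lesssim aW$. \qed

\end{document}
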